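\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Hom}{\mathrm{Hom}}
\begin{document}
\title[A uniform arithmeticity criterion]{A uniform arithmeticity criterion for\\ lattices acting on the hyperbolic ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A non-arithmetic quotient $X$ of the unit ball in~$\C^n$, $n\ge2$, of finite volume is known to contain only finitely many maximal totally geodesic subvarieties~$Z$. We prove a uniform version of this: $\sum_Z|\chi(Z)|\le C_n|\chi(X)|$, where $\chi$ is the Euler characteristic and the explicit constant $C_n$ depends only on the dimension. The linear dependence on $\chi(X)$ is optimal.

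For surfaces one can take $C_2=24$. So a compact ball quotient surface with more than $12\chi(X)$ totally geodesic complex curves is arithmetic. In a non-arithmetic one, all such curves arise from group elements lying in an explicit ball.

The proofs rest on a B\'ezout inequality for the leaves of a foliation along which a given section vanishes, applied to a Wronskian built from a Galois conjugate of the lattice.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Gamma$ be a lattice in $PU(n,1)$, $n\ge2$, acting on the unit ball $B=B(\C^n)$. A \emph{sub-ball} is a nonempty intersection $B'$ of $B$ with a complex affine subspace of dimension~$k$, where $1\le k<n$. We call $B'$ \emph{closed} if its stabilizer $\Gamma_{B'}$ acts on it with finite covolume, and \emph{maximal} if, in addition, it lies in no larger closed sub-ball. Closed sub-balls correspond to totally geodesic subvarieties of $\Gamma\backslash B$. Write $\chi$ for the rational Euler characteristic of a group, so that $|\chi|$ is a normalized covolume, and put
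\begin{displaymath}
\sigma(\Gamma)=\frac1{|\chi(\Gamma)|}\sum_{B'}|\chi(\Gamma_{B'})|\in[0,\infty],
\end{displaymath}
summing over the $\Gamma$-orbits of maximal sub-balls. Counting double cosets shows that $\sigma(\Gamma)$ is unchanged on passing to a subgroup of finite index. We shall prove that
\begin{displaymath}
\Gamma\ \text{not arithmetic}\quad\Longrightarrow\quad
\sigma(\Gamma)\le\begin{cases}24&\text{if }n=2,\\ (n+1)^{13n}&\text{for every }n.\end{cases}
\end{displaymath}

The enumeration of the fake projective planes by Prasad and Yeung~\cite{PY} and Cartwright and Steger~\cite{CS} is possible because their fundamental groups are arithmetic (see \cite{Kl}). Non-arithmetic lattices are much less well understood. Examples are known only for $n=2$ and~$3$ (see \cite{DM,DPP,Yu}). The main general theorem about them, due to Bader, Fisher, Miller and Stover~\cite{BFMS} and to Baldi and Ullmo~\cite{BU}, says that $\sigma(\Gamma)<\infty$. These proofs, by superrigidity and by the Ax--Schanuel theorem respectively, give no bound. Baldi and Urbanik~\cite{BUr} made the second approach effective for a given variety, and Lindenstrauss and Mohammadi~\cite{LM} obtained quantitative results for real hyperbolic 3-manifolds. To our knowledge, no bound depending only on the dimension was known.

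In Section~2, we consider a foliation by curves on a projective variety, and bound the degree of the union of the leaves on which a section of a vector bundle vanishes. This locus is defined by infinitely many derivatives of the section, but we show that the first few already control its degree. The question is related to the multiplicity estimates of Gabrielov~\cite{Ga}. The final inequality is the one for distinguished varieties used by Ein and Lazarsfeld~\cite{EL}.

In Section~3, we apply this to the foliation by complex lines of the projectivized tangent bundle of $\Gamma\backslash B$. As in~\cite{BU}, the starting point is that a Galois conjugate of $\Gamma$ gives a variation of Hodge structure, which acquires extra Hodge tensors along totally geodesic subvarieties. We detect these tensors by a Wronskian. Ratner's theorem is used, but superrigidity and Ax--Schanuel are not.

In Section~4, we calculate the constant 24 for $n=2$, by an argument resembling Salmon's flecnode bound for the lines on a surface in~$\PP^3$. We then relate the result to the certified searches of~\cite{CS}.

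The theorem of \cite{BFMS} also covers real hyperbolic submanifolds. Our method does not, and we do not claim that our constants are the best possible.

\section{General results}
Let $P$ be a smooth complex projective variety of dimension $d\ge2$. Let $\cA$ be a line bundle with a homomorphism $\cA\to T_P$ which is injective on fibres over a nonempty Zariski open set~$P^\circ$. It defines a foliation of $P^\circ$ by curves.

Let $s$ be a section of a vector bundle~$\cE$. Given a local frame of $\cE$ and a local generator $\delta$ of~$\cA$, form
\begin{displaymath}
j^ms=(s,\delta s,\ldots,\delta^ms).
\end{displaymath}
A change of frame or of $\delta$ multiplies this by an invertible, holomorphic, block triangular matrix. So $j^ms$ is a section of a vector bundle $J^m\cE$ on~$P$, which is an iterated extension of the bundles $\cE\otimes\cA^{-i}$, $0\le i\le m$.

Let $I_m\subset\cO_P$ be the ideal generated by the components of $j^ms$, and let $I_\infty=\bigcup_m I_m$. The zero set $\cZ(s)$ of $I_\infty$ in $P^\circ$ is the union of the leaves on which $s$ vanishes identically.

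\begin{theorem}\label{thm:bezout}
Suppose that $s\ne0$, and that $A$ is a nef line bundle for which $(J^{d-2}\cE)^\vee\otimes A$ is nef. Then
\begin{displaymath}
\sum_W A^{\dim W}\cdot W\le A^d,
\end{displaymath}
where $W$ runs over the closures in $P$ of the irreducible components of~$\cZ(s)$.
\end{theorem}

The proof needs two lemmas. The first is the classical property of Wronskians.

\begin{lemma}\label{lem:wronskian}
Let $u_1,\ldots,u_c$ be linearly independent holomorphic maps from a disc to~$\C^q$. Then their $(c-1)$-jets are linearly independent outside a discrete set.
\end{lemma}
\begin{proof}
Let $R_j$ be the span, over the field of meromorphic functions, of the rows of the $q\times c$ matrices $(u_1^{(i)},\ldots,u_c^{(i)})$, $i\le j$. If $R_j=R_{j+1}$, then $R_j$ is stable under differentiation, and the sequence is constant from there on. As $R_0\ne0$, it is constant from $R_{c-1}$ on. If $\dim R_{c-1}<c$, then at any point the rows of all orders span a proper subspace of~$\C^c$. So a nontrivial linear combination of the $u_i$ has zero Taylor series there, a contradiction.
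\end{proof}

Put $m=d-2$. Each $W$ in the theorem is a union of leaves, up to closure, and so its codimension $c$ satisfies $1\le c\le m+1$. As $W$ is a component of the zero set of~$I_\infty$, there is a prime divisor $E_W$ on the normalized blow-up of $I_\infty$ which maps onto~$W$. The general fibres of $E_W\to W$ have dimension $c-1$.

\begin{lemma}\label{lem:fibres}
The rational map to the bundle of lines in $J^m\cE$ defined by $j^ms$ is generically finite on a general fibre of $E_W\to W$.
\end{lemma}
\begin{proof}
Near a general point of~$W$, choose coordinates $(t,x)\in\C\times\C^{d-1}$ with $\delta=\partial/\partial t$, and write $s=\sum_is_i(x)t^i$. Let $J$ be the ideal generated by the components of all the~$s_i$. Then $J=I_\infty$ near this point. Indeed, ideals are closed, each $\delta^ks$ is a series with coefficients in~$J$, and
\begin{displaymath}
i!\,s_i(x)=\sum_{k\ge0}\frac{(-t)^k}{k!}\,\delta^{i+k}s.
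\end{displaymath}
So locally the normalized blow-up is the product of the $t$-disc and the normalized blow-up of $J$ in $x$-space. A branch of $E_W$ is the product of the disc and a divisor~$E_0$.

Near a general point of~$E_0$, let $u=0$ be its equation, so that $J=(u^\nu)$ for some $\nu\ge1$. Then $s=u^\nu\varphi$ with $\varphi$ holomorphic, and each $e\in E_0$ gives a nonzero vector-valued function $\varphi_e(t)$. Finitely many of its Taylor coefficients are the homogeneous coordinates which define the blow-up. They give a finite map on each fibre of $E_0$ over $x$-space, and hence an immersion at a general point $e$ of a general fibre.

It follows that $\varphi_e$ and its derivatives in $c-1$ independent directions along the fibre are $c$ linearly independent functions of~$t$. By Lemma~\ref{lem:wronskian}, their $m$-jets are linearly independent at a general~$t$. Since $u$ does not involve~$t$, we have $j^ms=u^\nu j^m\varphi$. So the map defined by $j^ms$ is regular at $(t,e)$, and its restriction to the fibre is an immersion there.
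\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bezout}]
Choose a smooth projective birational model $P'$ of $P$ which dominates the normalized blow-up of~$I_\infty$, and on which $I_m$ becomes $\cO(-F)$ for an effective divisor~$F$. The strict transforms of the~$E_W$, which we denote by the same symbols, are distinct components of~$F$.

The line bundle $\cO(-F)$ is a quotient of the pullback of $(J^m\cE)^\vee$, so $A-F$ is nef. Therefore
\begin{displaymath}
A^d\ge A^d-(A-F)^d=\sum_{j=0}^{d-1}F\cdot A^j\cdot(A-F)^{d-1-j},
\end{displaymath}
and every component of $F$ contributes non-negatively to every term.

Let $W$ have dimension $j$ and codimension~$c$. By the projection formula, $E_W\cdot A^j\cdot(A-F)^{c-1}$ is $A^j\cdot W$ times the degree of $(-F)^{c-1}$ on a general fibre of $E_W\to W$. On that fibre, $\cO(-F)$ is the pullback of the hyperplane bundle under the map in Lemma~\ref{lem:fibres}. So this degree is a positive integer. Summing over $W$ gives the result.
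\end{proof}

\section{Ball quotients}
\begin{theorem}\label{thm:main}
If $\Gamma\le PU(n,1)$ is a non-arithmetic lattice and $n\ge2$, then $\sigma(\Gamma)\le(n+1)^{13n}$.
\end{theorem}

\begin{corollary}\label{cor:count}
If $\Gamma$ is also torsion-free, then $X=\Gamma\backslash B$ has at most $(n+1)^{13n}|\chi(X)|$ maximal totally geodesic subvarieties of positive dimension.
\end{corollary}
\begin{proof}
Each $\chi(\Gamma_{B'})$ is a nonzero integer.
\end{proof}

\begin{remark}
The non-arithmetic lattices of \cite{DM} contain complex reflections, whose mirrors are closed sub-balls. So $\sigma(\Gamma)>0$ for these lattices and all their subgroups of finite index. The bound on $\sum|\chi(\Gamma_{B'})|$ therefore cannot be replaced by one which is $o(|\chi(\Gamma)|)$.
\end{remark}

To prove Theorem~\ref{thm:main} we may pass to a subgroup of finite index. So from now on $\Gamma$ is a neat lattice in $SU(n,1)$. Then $X=\Gamma\backslash B$ has a smooth projective toroidal compactification $\bar X$ with smooth boundary~$D$, which is empty if $\Gamma$ is cocompact.

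Flat bundles with unipotent monodromy around~$D$, and their Hodge filtrations, are always extended to $\bar X$ by the canonical extension~\cite{Sch}. Let $V$ be the flat bundle of rank $n+1$ given by the standard representation, let $L\subset V$ be the tautological negative line, and put $h=c_1(L)$. We use the following standard facts (see \cite{Mu}, and \cite[\S5]{Ko} for the last):
\begin{itemize}
\item differentiating $L$ gives an isomorphism $T_{\bar X}(-\log D)\cong\Hom(L,V/L)$;
\item rationally, $c(\Omega^1_{\bar X}(\log D))=(1+h)^{n+1}$, and so $|\chi(\Gamma)|=(n+1)h^n$;
\item if $B'$ is a closed sub-ball of dimension~$k$, and $\bar Z$ is the closure of its image in~$\bar X$, then $|\chi(\Gamma_{B'})|=(k+1)\,h^k\cdot\bar Z$.
\end{itemize}

Let $\pi:P\to\bar X$ be the bundle of lines in $T_{\bar X}(-\log D)$. Put $P^\circ=\pi^{-1}(X)$ and $\xi=c_1(\cO_P(1))$. Then $\dim P=2n-1$, and the Segre classes of $\Omega^1_{\bar X}(\log D)$ give
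\begin{equation}\label{eq:segre}
\xi^{2n-1}=\binom{2n}{n}h^n,\qquad\text{and}\qquad h\cdot\xi^2=3h^2\ \text{ if }n=2.
\end{equation}

A point of $P$ is a plane $M$ with $L\subset M\subset V$. Differentiating $M$ gives a surjection $T_P(-\log\pi^{-1}D)\to\Hom(M,V/M)$. Its kernel maps isomorphically to $\Hom(L,M/L)=\cO_P(-1)$. We take this kernel as the bundle $\cA$ of Section~2. The leaves in $P^\circ$ are the tangent lifts of the complex lines of~$B$. For a closed sub-ball~$B'$ of dimension~$k$, let $P(B')\subset P^\circ$ be the image of its projectivized tangent bundle. It has dimension $2k-1$.

Call a representation $\rho:\Gamma\to SL(r,\C)$ \emph{admissible} if
\begin{itemize}
\item[(a)] it underlies a polarized complex variation of Hodge structure $E$ on~$X$, with unipotent monodromy around~$D$,
\item[(b)] it is not unitary, and
\item[(c)] $\{(\gamma,\rho(\gamma)):\gamma\in\Gamma\}$ is Zariski dense in $SL(n+1,\C)\times SL(r,\C)$.
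\end{itemize}
We shall deduce Theorem~\ref{thm:main} from the next result, which applies to arithmetic lattices too.

\begin{theorem}\label{thm:vhs}
Let $\rho$ be admissible. Then
\begin{displaymath}
\sum|\chi(\Gamma_{B'})|\le(4r^5+4n)^{2n}\,|\chi(\Gamma)|,
\end{displaymath}
where the sum is over the orbits of those maximal $B'$ for which $\rho(\Gamma_{B'})$ commutes with a non-scalar matrix.
\end{theorem}

\begin{lemma}\label{lem:conjugate}
If $\Gamma$ is not arithmetic, there is an automorphism $\tau$ of $\C$ such that $\rho(\gamma)=\tau(\gamma)$, with $\tau$ applied to the matrix entries, is admissible.
\end{lemma}
\begin{proof}
Let $k$ be the adjoint trace field of~$\Gamma$, and $\mathbf G$ the associated $k$-form of $SU(n,1)$. By \cite[Theorem~1.5]{BFMS}, which uses the integrality theorem of~\cite{EG}, there is a real embedding of~$k$, other than the identity, at which $\mathbf G$ is not compact. Extend it to an automorphism $\tau$ of~$\C$. As $\Gamma$ is Zariski dense, $\rho$ is not unitary.

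Local rigidity of $\Gamma$ gives (a), by \cite[Lemma~4.5]{Si} if $\Gamma$ is cocompact, and by its quasi-projective version in general (see \cite{BU} and the proof of \cite[Theorem~1.5]{BFMS}).

If (c) failed, then by Goursat's lemma $\rho$ would agree projectively with an algebraic automorphism of $PGL(n+1,\C)$. Such an automorphism preserves adjoint traces, so $\tau$ would fix~$k$.
\end{proof}

In the remaining lemmas $\rho$ is admissible. We write $F^p$ for the Hodge filtration of~$E$, and $E^p$ for its graded pieces.

\begin{lemma}\label{lem:nef}
The bundles $\Hom(E^i,E^j)\otimes L^{r^3}$ are nef on~$\bar X$, and so is the smallest nonzero~$F^p$. The classes $h$, $\xi-h$ and $\xi$ are nef on~$P$.
\end{lemma}
\begin{proof}
Restrict $E$ to a complex line $\{|z|<1\}$ in~$B$. Let $\theta$ be the Higgs field evaluated on $\partial/\partial z$, and let $|\cdot|$ be the Hilbert--Schmidt norm. The curvature of the Hodge metric on $\bigoplus E^p$ is $[\theta^*,\theta]$, and that of $L$ is $(1-|z|^2)^{-2}$.

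As $\rho$ is irreducible, the degrees $p$ which occur are consecutive. Let $Y$ act on $E^p$ by $p-p_0$, where $p_0$ is the midpoint of their range. Then $|Y|^2\le r^3/4$ and $\mathrm{tr}(Y[\theta^*,\theta])=|\theta|^2$. The Bochner formula and the Cauchy--Schwarz inequality give
\begin{displaymath}
\partial_z\partial_{\bar z}\log|\theta|^2\ge\frac{|[\theta^*,\theta]|^2}{|\theta|^2}\ge\frac4{r^3}|\theta|^2
\end{displaymath}
where $\theta\ne0$. By the Ahlfors--Schwarz lemma, $|\theta|^2\le\frac12r^3(1-|z|^2)^{-2}$.

The curvature of $\Hom(E^i,E^j)$ has operator norm at most $2|\theta|^2$. Since every tangent vector of $B$ is tangent to a complex line, $\Hom(E^i,E^j)\otimes L^{r^3}$ is Griffiths semipositive on~$X$. So is the smallest~$F^p$, on which the curvature is $\theta^*\theta$.

Near~$D$, the Hodge norms of local frames and of their duals grow at most like a power of a logarithm~\cite{Sch}. So the induced singular metrics on the tautological line bundles are semipositive with zero Lelong numbers, and the bundles are nef (see~\cite{FF}).

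The statement about the smallest $F^p$ holds equally for $V$ and~$V^\vee$. So $L$ and $(V/L)^\vee$ are nef. Finally, $\cO_P(1)\otimes L^{-1}$ is a quotient of $\pi^*(V/L)^\vee$.
\end{proof}

\begin{lemma}\label{lem:ratner}
An irreducible closed subvariety $W\subsetneq P^\circ$ which is a union of leaves equals $P(B')$ for some closed sub-ball~$B'$.
\end{lemma}
\begin{proof}
The space $P^\circ$ is a quotient of $\Gamma\backslash SU(n,1)$ by a compact group, and the leaves are the images of the orbits of $H=SU(1,1)$. By Ratner's theorem~\cite{Ra}, the closure of an $H$-orbit is an orbit, of finite volume, of a closed subgroup $S\supset H$.

By \cite[\S2.1]{BFMS}, such an $S$ preserves a totally geodesic subspace and contains the standard simple subgroup acting transitively on it. This subspace contains a complex line, and so is complex. Hence the closure of any leaf is either $P^\circ$ or $P(B')$ for a closed sub-ball~$B'$.

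There are only countably many closed sub-balls, since each is spanned by finitely many axes of elements of~$\Gamma$. So $W$ is a countable union of closed analytic sets $P(B')$. By Baire's theorem and irreducibility, it is one of them.
\end{proof}

We now construct the section to which Theorem~\ref{thm:bezout} will be applied. Let $U$ be an irreducible algebraic representation of $SL(r,\C)$, of dimension~$g$. Let $\cU$ be the flat bundle obtained from it via~$\rho$, and let $q:\cU\to Q$ be a surjection onto a nonzero vector bundle on~$\bar X$. Extending a vector to a flat section along a leaf, applying~$q$, and taking the jet, we get a map
\begin{displaymath}
e:\pi^*\cU\longrightarrow J^{g-1}(\pi^*Q).
\end{displaymath}
This map is holomorphic on all of~$P$. Indeed, as $\delta$ is a logarithmic vector field, the matrix $N$ of $\nabla_\delta$ in a local frame is holomorphic, and the components of $e$ are $q_0=q$ and $q_{i+1}=\delta q_i-q_iN$. Since $\det\cU$ is trivial, we get a section
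\begin{equation}\label{eq:wronskian}
s=\textstyle\bigwedge^ge\ \in\ H^0\bigl(P,\bigwedge^gJ^{g-1}(\pi^*Q)\bigr).
\end{equation}
For a complex line $\ell$ in~$B$, let $U(\ell)\subset U$ consist of the flat sections on which $q$ vanishes along the whole of~$\ell$. By Lemma~\ref{lem:wronskian}, applied to $U/U(\ell)$, the kernel of $e$ at a general point of the corresponding leaf is exactly~$U(\ell)$. In particular, $s$ vanishes on that leaf if and only if $U(\ell)\ne0$.

\begin{lemma}\label{lem:nonzero}
The section $s$ is not identically zero.
\end{lemma}
\begin{proof}
Suppose that it is. Work on the projectivized tangent bundle of~$B$, and let $t$ be the generic dimension of $\ker e$. Then $t>0$, and $t<g$ because $q\ne0$. At a point where $\dim\ker e=t$, this kernel contains $U(\ell)$, and $\dim U(\ell)\ge t$ by the remark just made. So the two are equal. Thus $\ell\mapsto U(\ell)$ defines a meromorphic map $\Phi$ from the space of lines meeting $B$ to the Grassmannian of $t$-planes in~$U$.

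For $z\ne z'$ in~$B$, let $\Psi(z,z')$ be the value of $\Phi$ at the line joining $z$ and~$z'$. Choose a polydisc in $B\times B$ on which $\Psi$ is holomorphic, with values in an affine chart. The lines through a point $z\in B$ form a complete $\PP^{n-1}$, on which meromorphic functions are rational. So on the polydisc, $\Psi$ is rational in $z'$ for fixed~$z$, and likewise rational in $z$ for fixed~$z'$. A holomorphic function which is rational in each variable separately is rational \cite[Chapter~IX]{BM}. Hence $\Psi$ is a rational map on $\PP^n\times\PP^n$.

The pairs $(a,b)\in SL(n+1,\C)\times SL(r,\C)$ for which
\begin{displaymath}
\Psi(a.z,a.z')=b.\Psi(z,z')
\end{displaymath}
holds identically form a Zariski closed set. It contains every $(\gamma,\rho(\gamma))$, and so by (c) it contains every pair. Taking $a=1$, we see that the values of $\Psi$ are $SL(r,\C)$-invariant subspaces of~$U$. This contradicts $0<t<g$.
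\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vhs}]
Take $U=\mathfrak{sl}(r,\C)$, so that $g=r^2-1$, and take $Q=\cU/F^0\cU$. By (b), $E$ has at least two Hodge degrees, and so $Q\ne0$. Let $s$ be the section \eqref{eq:wronskian}, and $\cE$ the bundle in which it takes its values.

Let $B'$ be one of the sub-balls in the sum. The space of flat sections of $\cU$ over $\Gamma_{B'}\backslash B'$ is nonzero. By the theorem of the fixed part \cite{Sch,De}, it is graded by Hodge degree. It is also stable under taking adjoints for the polarization, which exchanges the degrees $p$ and~$-p$. So it contains a nonzero section of $F^0\cU$. Thus $U(\ell)\ne0$ for every line $\ell\subset B'$, and $P(B')\subset\cZ(s)$.

By Lemmas~\ref{lem:nonzero} and~\ref{lem:ratner}, an irreducible component of $\cZ(s)$ containing $P(B')$ has the form $P(B'')$, with $B''$ a closed sub-ball. Some translate of $B''$ contains~$B'$. As $B'$ is maximal, $P(B')$ is itself a component of~$\cZ(s)$. Inequivalent sub-balls give different components.

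Next we choose~$A$. The bundle $Q^\vee$ is an iterated extension of bundles $\Hom(E^i,E^j)$. Nefness is preserved by extensions, tensor products and exterior powers \cite[\S6.2]{La}. So Lemma~\ref{lem:nef} shows in turn that
\begin{displaymath}
\bigl(J^{g-1}(\pi^*Q)\bigr)^\vee\otimes\cO_P(g-1+r^3)\qquad\text{and}\qquad
(J^{2n-3}\cE)^\vee\otimes\cO_P(a)
\end{displaymath}
are nef, provided that $a\ge g(g-1+r^3)+2n-3$. We take $a=2r^5+2n$ and $A=\cO_P(a)$.

Let $W$ be the closure of $P(B')$, let $k=\dim B'$, and put $\bar Z=\pi(W)$. The general fibre of $W\to\bar Z$ is a linear $\PP^{k-1}$. As $h$ and $\xi-h$ are nef,
\begin{displaymath}
A^{2k-1}\cdot W\ge a\,\xi^{k-1}\cdot h^k\cdot W=a\,h^k\cdot\bar Z\ge\frac a{n+1}\,|\chi(\Gamma_{B'})|.
\end{displaymath}
Theorem~\ref{thm:bezout} and \eqref{eq:segre} now give
\begin{displaymath}
\sum|\chi(\Gamma_{B'})|\le(n+1)\,a^{2n-2}\binom{2n}{n}h^n\le(2a)^{2n}\,|\chi(\Gamma)|.\qedhere
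\end{displaymath}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\rho$ as in Lemma~\ref{lem:conjugate}, so that $r=n+1$. For any sub-ball~$B'$, the group $\Gamma_{B'}$ commutes with the orthogonal projection onto the subspace of $\C^{n+1}$ defining~$B'$. Applying~$\tau$, we see that $\rho(\Gamma_{B'})$ commutes with a non-scalar matrix. So the sum in Theorem~\ref{thm:vhs} is over all the maximal sub-balls. Finally, $r\ge3$ gives $(4r^5+4n)^{2n}\le(5r^5)^{2n}\le r^{13n}$.
\end{proof}

\section{Calculation of the constant for $n=2$}
When $n=2$, a Wronskian of order two suffices, and it is a section of a line bundle. Here every closed sub-ball is a complex line, and is maximal.

\begin{theorem}\label{thm:surface}
If $\Gamma\le PU(2,1)$ is a non-arithmetic lattice, then $\sigma(\Gamma)\le24$.
\end{theorem}

\begin{corollary}\label{cor:surface}
Suppose that $\Gamma$ is also cocompact and torsion-free, and let $X=\Gamma\backslash B(\C^2)$.
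\begin{itemize}
\item[(i)] The surface $X$ contains at most $12\chi(X)$ totally geodesic complex curves.
\item[(ii)] Normalize the metric by $d(0,z)=\tanh^{-1}|z|$, and let $r_0$ be the circumradius of the Dirichlet domain of $\Gamma$ centered at~$0$. Then each of these curves is the image of the complex line containing the axis of some $\gamma\in\Gamma\setminus\{1\}$ with
\begin{displaymath}
d(\gamma.0,0)\le2r_0+\log\bigl(48\chi(X)+2\bigr).
\end{displaymath}
\end{itemize}
\end{corollary}
\begin{proof}
Let the normalization of such a curve have genus~$g$. Then $2\le2g-2\le24\chi(X)$, and summing the lower bound over the curves gives~(i).

A closed surface of genus $g$ and curvature $-1$ has a closed geodesic of length at most $2\log(4g-2)$ \cite[Lemma~5.2.1]{Bu}. Complex lines have curvature $-4$ in our normalization. So the curve contains a closed geodesic of length at most $\log(48\chi(X)+2)$. Represent this by an element $\gamma$ whose axis meets the Dirichlet domain.
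\end{proof}

The set of elements in (ii) is finite, and \cite[Theorem~2.1]{CS} provides a test that a search has found all of them. So the same kind of computation which gives a presentation of $\Gamma$ gives a complete finite list of candidates for its totally geodesic curves.

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
We keep the notation of Section~3, with $\rho$ as in Lemma~\ref{lem:conjugate}. The Hodge numbers of $E$ are $(1,2)$, $(2,1)$ or $(1,1,1)$. Replacing $\rho$ by its dual if necessary, we may assume that the smallest nonzero $F^p$ is a line bundle~$L'$. Its class $h'$ is nef, by Lemma~\ref{lem:nef}.

Apply the construction \eqref{eq:wronskian} to $\cU=E^\vee$ and $Q=(L')^\vee$. As $g=3$, we get a section $s$ of a line bundle of class $3\xi-3h'$, and $s\ne0$ by Lemma~\ref{lem:nonzero}.

Let $B'$ be a closed complex line, and let $C\subset P$ be the closure of the curve $P(B')$. The matrices commuting with $\Gamma_{B'}$ form a commutative algebra spanned by two complementary projections, and so the same holds for $\rho(\Gamma_{B'})$. By the theorem of the fixed part, this algebra is graded by Hodge degree. An element of nonzero degree is nilpotent, and so both projections have degree~$0$. Thus, over~$B'$, the line bundle $L'$ lies in one of the two flat summands of~$E$. A nonzero flat linear form therefore vanishes on~$L'$, and $s$ vanishes on~$C$.

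Let $\Sigma_1,\Sigma_2,\ldots$ be the components of the divisor of $s$ which meet~$P^\circ$, and let $\mu_i$ be their multiplicities. Each curve $C$ lies in some~$\Sigma_i$. By Lemma~\ref{lem:ratner}, no surface in $P^\circ$ is a union of leaves, and so the foliation is generically transverse to~$\Sigma_i$.

It follows that $\delta^js$ vanishes on $\Sigma_i$ for $j<\mu_i$, and that $\delta^{\mu_i}s$ does not. The restriction of $\delta^{\mu_i}s$ to $\Sigma_i$ is therefore a well-defined nonzero section of a line bundle of class $(3+\mu_i)\xi-3h'$. It vanishes on each $C\subset\Sigma_i$, because $C$ is the closure of a leaf on which $s$ is zero. As $h$, $h'$ and $\xi$ are nef,
\begin{displaymath}
\sum_{C\subset\Sigma_i}h\cdot C\le h\cdot\bigl((3+\mu_i)\xi-3h'\bigr)\cdot\Sigma_i\le4\mu_i\,h\cdot\xi\cdot\Sigma_i.
\end{displaymath}
Summing over~$i$ and using \eqref{eq:segre}, we get
\begin{displaymath}
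\sum_Ch\cdot C\le4\,h\cdot\xi\cdot(3\xi-3h')\le12\,h\cdot\xi^2=36h^2.
\end{displaymath}
Since $|\chi(\Gamma_{B'})|=2\,h\cdot C$ and $\chi(\Gamma)=3h^2$, this says that $\sigma(\Gamma)\le24$.
\end{proof}

\end{document}
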